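\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Li}{\operatorname{Li}_3}
\newcommand{\GW}{Gromov--Witten}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Differential transcendence of Gromov--Witten invariants]
{Differential Transcendence of Genus Zero Gromov--Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed symplectic six-manifold whose small quantum product has a structure constant satisfying no algebraic differential equation, and a symplectic Calabi--Yau manifold with the same property. We also construct a symplectic Calabi--Yau six-manifold whose genus zero invariants are governed by no algebraic Picard--Fuchs system, whatever the mirror map. The proofs rest on a closed formula for all genus zero invariants of a family of non-Hamiltonian circle actions.
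\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this article is to show that the initial data for reconstruction in genus zero \GW\ theory need not obey any differential equation. Our starting point is Rose's extension to stacks of a theorem of Kontsevich and Manin \cite{KM}.

\begin{thm}[\cite{Rose}]\label{rose}
Let $\mathcal X$ be a smooth Deligne--Mumford stack with projective coarse space. Assume that only finitely many effective classes have anticanonical degree below any given bound, and that untwisted divisors generate some specialization of the small quantum ring. Then the $3$-point invariants determine the genus zero theory of $\mathcal X$.
\end{thm}

Under the first hypothesis the $3$-point functions
\[
\cor{\gamma_1,\gamma_2,\gamma_3}=\sum_\beta\langle\gamma_1,\gamma_2,\gamma_3\rangle_\beta\,\bq^\beta
\]
are polynomials, so finitely many numbers and the WDVV equations determine everything. For a Calabi--Yau threefold they are usually infinite series, and WDVV says nothing about them. There mirror symmetry supplies differential equations of another kind. The $3$-point functions are expressed through solutions of a Picard--Fuchs system, and consequently satisfy algebraic differential equations themselves \cite{KLRY,Zu}.

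Two questions arise. Are the $3$-point functions always differentially algebraic? And in the Calabi--Yau case, do they always come from a Picard--Fuchs system? The second is part of the problem, stressed in \cite{LR}, of finding the class of spaces for which mirror symmetry holds. \GW\ invariants are symplectic invariants, and we show that for closed symplectic manifolds both answers are negative. For $P\in H^2(X,\bR)$ let $\partial_P$ be the derivation $\bq^\beta\mapsto(P\cdot\beta)\bq^\beta$.

\begin{thm}\label{A}
\begin{enumerate}
\item There are a closed symplectic six-manifold $X$ and a class $P\in H^2(X,\bR)$ such that the series
\[
\partial_P^k\cor{P,P,P},\qquad k=0,1,2,\dots,
\]
are algebraically independent over the field generated over $\bC$ by the $\bq^\beta$.
\item There is a closed symplectic manifold of real dimension $14$ with $c_1=0$ which has a $3$-point function with the same property.
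\end{enumerate}
\end{thm}

Thus the structure constants of quantum cohomology can generate a differential field of infinite transcendence degree. In the classical dimension of mirror symmetry we prove the following.

\begin{thm}\label{B}
There is a closed symplectic six-manifold with $c_1=0$ which has no algebraic mirror in the sense of Definition \ref{mirror}.
\end{thm}

That definition asks only for an algebraic flat connection with the predicted periods, after an arbitrary local analytic change of coordinates. It does not ask for a mirror manifold, a polarization or regular singularities. So the obstruction differs from the familiar one for rigid Calabi--Yau threefolds: it lies in the curve counts and not in the Hodge numbers. By deformation invariance, the symplectic forms in both theorems may be taken integral.

The six-manifolds are non-Hamiltonian circle actions, built by the gluing method of McDuff \cite{McD}, whose original example has $c_1=0$ \cite{CK}. Our local pieces are conic bundles like those in \cite{AAK}, and the construction is analogous to a symplectic conifold transition \cite{STY}. Theorem \ref{formula} expresses the genus zero invariants through the intersection numbers of a Lagrangian surface with its iterates under a symplectomorphism. Counts of holomorphic tori were related to such dynamical data in \cite{IP1,FS}. In Theorem \ref{A} we arrange for a twisted relative of the elliptic gamma function \cite{Ru} to appear, and then adapt the proof of H\"older's theorem on the gamma function. We know of no earlier example of either phenomenon.

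Our manifolds have infinite fundamental group, and the construction is essentially non-K\"ahler. We do not settle the two questions for projective varieties or stacks.

Section 1 recalls the symplectic sum formula and defines algebraic mirrors. Section 2 constructs the manifolds and computes their quantum products. Theorem \ref{A} is proved in Section 3 and Theorem \ref{B} in Section 4. The appendix lists the first invariants.

\section{Gromov--Witten Theory of Six-Manifolds}

\subsection{Invariants}
We use the genus zero invariants of \cite{MS}, with curve classes taken modulo torsion. Let $X$ be a closed symplectic six-manifold. A class $\beta\ne0$ with $c_1\cdot\beta=0$ has an invariant $N_\beta\in\bQ$ without insertions. By the divisor and dimension axioms, it determines all primary genus zero invariants in class $\beta$. By Gromov compactness, only finitely many $\beta$ of bounded area have $N_\beta\neq0$.

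\subsection{The sum formula}
Suppose $X$ is the symplectic sum of $X_-$ and $X_+$ along a four-manifold $V$, possibly disconnected. There is a map $X\to X_-\cup_VX_+$ which collapses a circle bundle over $V$. Its kernel on $H_2$ is generated by the \emph{rim tori}, which are the preimages of loops in $V$.

Fix a class $\beta\in H_2(X_\pm)$ and $r$ positive contact orders with sum $V\cdot\beta$. The genus zero relative stable maps with these data define, by evaluation at the contact points, a class
\begin{equation}\label{rel}
I\in H_{2(c_1\cdot\beta-V\cdot\beta+r)}(V^r,\bQ).
\end{equation}
It is a deformation invariant of the pair $(X_\pm,V)$.

\begin{thm}[\cite{LR,IP2}; see also \cite{TZ}]\label{sum}
The sum of the $N_\beta$ over all $\beta$ with a given image in $H_2(X_-\cup_VX_+)$ equals
\[
\sum_\Gamma\frac{\prod_em_e}{|\operatorname{Aut}\Gamma|}\ \Delta_\Gamma\cdot\prod_vI_v .
\]
Here $\Gamma$ runs over trees whose vertices $v$ are labelled by a sign and a class in $H_2(X_\pm)$, these classes adding up to the given one. Each edge $e$ joins vertices of opposite signs and carries a contact order $m_e$. The class $I_v$ is \eqref{rel}, and $\Delta_\Gamma$ is the product of one diagonal of $V$ for each edge.
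\end{thm}

The compactness theorem underlying this formula also shows that every genus zero invariant in class $\beta$ vanishes unless the image of $\beta$ is represented by such a tree of relative stable maps with matching contact points.

\subsection{Algebraic mirrors}
Suppose now that $c_1(X)=0$. Let $\tau_1,\dots,\tau_b$ be linear coordinates on $H^2(X,\bC)$. Assume that the potential
\[
\sF(\tau)=\frac16\int_X\tau^3+\sum_{\beta\neq0}N_\beta e^{\tau\cdot\beta}
\]
converges on some open set. Its \emph{period vector} is
\begin{equation}\label{period}
\Pi=\Big(1,\ \tau_i,\ \partial_i\sF,\ 2\sF-\sum_i\tau_i\partial_i\sF\Big)\in\bC^{2b+2}.
\end{equation}

\begin{defn}\label{mirror}
An \emph{algebraic mirror} of $X$ consists of a smooth irreducible complex variety $S$ of dimension $b$, an algebraic vector bundle of rank $2b+2$ on $S$ with a flat algebraic connection, and an algebraic section of this bundle. We require that, under some biholomorphism between an open subset of $S$ and an open subset of the domain of $\sF$, the components of the section in some flat frame are proportional to $\Pi$.
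\end{defn}

Classical mirror symmetry provides such data, namely the Gauss--Manin connection and the holomorphic volume form of the mirror family.

\section{Quantum Cohomology of a Family of Circle Actions}

Throughout this section we fix:
\begin{enumerate}
\item a closed connected symplectic four-manifold $(M,\Omega)$ with $\pi_2(M)=0$;
\item a symplectomorphism $\phi$ of $M$;
\item a connected oriented Lagrangian surface $Z\subset M$ of genus at least two, whose class lies in the image of $1-\phi_*$ on $H_2(M,\bR)$.
\end{enumerate}
Let $z$ be the Poincar\'e dual of $Z$. It lies in the image of $1-\phi^*$, and $z^2=-\chi(Z)>0$. Let
\[
Y=M\times[0,1]\,/\,(x,1)\sim(\phi(x),0)
\]
be the mapping torus, with projection $s:Y\to\bR/\bZ$ and vertical tangent bundle $T^v$. Put $Z_-=Z\times\{\frac13\}$, and let $Z_+$ be $Z\times\{\frac23\}$ with the opposite orientation.

\subsection{The construction}

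\begin{prop}\label{construct}
There is a closed symplectic six-manifold $X=X(M,\phi,Z)$ with a symplectic circle action, quotient map $\pi:X\to Y$, and circle-valued moment map $s\circ\pi$. The fixed set is $Z_-\cup Z_+$, with these as its symplectic orientations, and the action is free elsewhere. The circle bundle is trivial outside a tubular neighborhood of $Z\times[\frac13,\frac23]$. Moreover $c_1(X)=\pi^*c_1(T^v)$.
\end{prop}

\begin{proof}
\emph{The local model.} Let $\omega$ be a symplectic form on $M$ and $C\subset M$ a closed $\omega$-symplectic surface. Take Hermitian line bundles $L_1,L_2$ with unitary connections, and a section $\sigma$ of $L_1\otimes L_2$ cutting out the oriented surface $C$ transversally. Near $C$ the kernel of $\nabla\sigma$ is a symplectic subbundle of $TM$. Using it and its symplectic complement, choose an $\omega$-compatible almost complex structure $J_M$ for which $\nabla\sigma$ is complex linear near $C$.

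For $(v_1,v_2)\in L_1\oplus L_2$, let $r_i$ be the area of the disc of radius $|v_i|$. Let $\alpha_i$ be the connection forms, normalized to have fibre integral one. Consider the manifold
\begin{equation}\label{model}
\{(x,v_1,v_2):\ v_1v_2=\epsilon\sigma(x),\ |r_1-r_2|\le\delta\}
\end{equation}
with the closed form $\omega+d(r_1\alpha_1+r_2\alpha_2)$. The circle acts with weights $(1,-1)$, moment map $\mu=r_1-r_2$ and fixed set $C$. On a level of $\mu$, both $r_i$ are increasing functions of $|\sigma|$ and $dr_1=dr_2$. So the reduced form on $M\setminus C$ is
\[
\omega+r_1\,d\alpha_1+r_2\,d\alpha_2+dr_1\wedge\vartheta,
\]
where $\vartheta$ is the pullback by $\sigma$ of the connection form of $L_1\otimes L_2$. The two middle terms are $O(\delta+\epsilon)$. Near $C$, the last term is a nonnegative multiple of the pullback by $\nabla\sigma$ of the fibre area form, so it is nonnegative on $J_M$-complex lines. Away from $C$ it is $O(\epsilon)$. Hence all reduced forms tame $J_M$ when $\delta$ and $\epsilon$ are small, and the form on \eqref{model} is nondegenerate off the fixed set. At a fixed point the tangent space is $TC\oplus L_1\oplus L_2$, which is symplectic too. The class of the reduced form is $[\omega]-\mu\, c_1(L_1)$ for $\mu>0$ and $[\omega]+\mu\, c_1(L_2)$ for $\mu<0$.

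\emph{Gluing.} Choose $\eta\in H^2(M,\bR)$ with $\phi^*\eta=\eta-z/3$. Squaring gives
\[
\eta\cdot z=z^2/6>0,\qquad(\eta-z/3)\cdot z=-z^2/6<0 .
\]
We can therefore choose a continuous path $\eta_s$ of closed $2$-forms, smooth for $s\ne\frac13,\frac23$, as follows. Its class is $\eta$, then $\eta-(s-\frac13)z$, then $\eta-z/3$ on the three thirds of $[0,1]$. The form $\eta_{1/3}$ is positive on $Z$, and $\eta_{2/3}$ is negative on $Z$. The path is constant near each end, and $\eta_1=\phi^*\eta_0$. For large $N$ all the forms $\omega_s=N\Omega+\eta_s$ are symplectic. Since $\Omega$ vanishes on $Z$, the surfaces $Z_-$ and $Z_+$ are symplectic for $\omega_{1/3}$ and $\omega_{2/3}$ respectively.

Let $L$ be the line bundle of $Z$, trivialized by its section outside a tubular neighborhood. Near $s=\frac13$ use the model for $C=Z_-$ and $(L_1,L_2)=(L,\bC)$. Near $s=\frac23$ use the model for $C=Z_+$ and $(L_1,L_2)=(\bC,L^{-1})$. The reduced forms of the models are cohomologous to $\omega_s$, and for small $\delta$ both tame $J_M$. By linear interpolation we may thus modify $\omega_s$ so that it agrees with the reduced forms near the two critical levels.

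The remaining levels are the trivial circle bundle over the outer thirds and the circle bundle of $L$ over the middle third. There an invariant closed form with moment map $s$ and reduced forms $\omega_s$ is given by $\omega_s+ds\wedge\alpha_s$, where $\alpha_s$ is a family of connections with $d\alpha_s=\partial_s\omega_s$. Such connections exist by our choice of classes. They form a convex set, so we can take them to match the models and to be trivial near $s=0,1$. Glue the two ends by $\phi\times\mathrm{id}_{S^1}$.

Off the fixed set we have $TX\cong\pi^*T^v\oplus\bC$, since the reduced forms are homotopic to $\Omega$ through nondegenerate forms. The fixed set has codimension four, so $c_1(X)=\pi^*c_1(T^v)$.
\end{proof}

\subsection{Curve classes}
Taking preimages of paths defines a homomorphism
\[
\iota:H_1(Y,Z_-\cup Z_+)\to H_2(X).
\]
Its image contains the rim tori of every level, and $c_1(X)$ vanishes on its image. We orient it so that $\iota(\ell)$ has area $\int_\ell ds$.

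Fix also a class $u\in H^1(Y,\bZ)$, possibly zero, which restricts to zero on $Z_-$. We claim that there are $P,Q,U\in H^2(X,\bR)$ with
\begin{equation}\label{PQU}
P\cdot\iota(\ell)=n_{1/2}(\ell)-n_0(\ell),\qquad Q\cdot\iota(\ell)=n_0(\ell),\qquad U\cdot\iota(\ell)=\int_\ell u .
\end{equation}
Here $n_s(\ell)$ is the intersection number of $\ell$ with the level $s$, and $u$ is represented by a form vanishing on the tubular neighborhood of $Z\times[\frac13,\frac23]$.

To see this, choose a connection $\alpha$ on the free part of $X$ which is flat outside that neighborhood. Suppose $\gamma$ is a closed $1$-form on $Y$ which vanishes near $Z_\pm$, and $\gamma\wedge d\alpha=d\xi$ for a $2$-form $\xi$ on $Y$. Then $\gamma\wedge\alpha+\xi$ is a closed form on $X$, whose integral over $\iota(\ell)$ is $\int_\ell\gamma$. If $\gamma$ is $u$ or a bump form at level $0$, then $\gamma\wedge d\alpha=0$. If $\gamma$ is a bump form at level $\frac12$, then $\gamma\wedge d\alpha$ is Poincar\'e dual up to sign to $Z\times\{\frac12\}$, which is zero in $H_2(Y,\bR)$ by assumption (3). This proves the claim.

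The class $u$ determines a $\bZ$-cover $\tilde M$ of $M$, with deck transformation $t$, together with a lift $\tilde\phi$ of $\phi$. Choose a lift $\tilde Z$ of $Z$ and define Laurent polynomials
\[
c_k(t)=\sum_jc_{k,j}t^j,\qquad c_{k,j}=\tilde\phi^k(\tilde Z)\cdot t^j\tilde Z .
\]
In particular $c_0=z^2$.

\subsection{The invariants}
Write $\Li(x)=\sum_{m\geq1}x^m/m^3$ and
\[
F(p,q,t)=\sum_{\beta\ne0}N_\beta\,p^{P\cdot\beta}q^{Q\cdot\beta}t^{U\cdot\beta}.
\]

\begin{thm}\label{formula}
The genus zero invariants of $X$ vanish in all classes outside the image of $\iota$, and
\[
F=-c_0\Li(p)+\sum_{k\ge1}\sum_jc_{k,j}\Big(2\Li(q^kt^j)-\Li(pq^kt^j)-\Li(p^{-1}q^kt^j)\Big).
\]
\end{thm}

\begin{proof}
Cutting at the levels $0$ and $\frac12$ presents $X$ as a symplectic sum of $X_-\supset Z_-$ and $X_+\supset Z_+$ along $V=M\sqcup M$. Each piece has a bottom and a top copy of $M$. The top of $X_-$ is glued to the bottom of $X_+$ by the identity, and the top of $X_+$ to the bottom of $X_-$ by $\phi$.

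\emph{Relative invariants.} Moving the cuts through regular levels deforms each piece to a cut of its model \eqref{model}. This maps to $M$. Its fibres are spheres joining the bottom to the top, except that over $Z$ they break into two spheres.

Choose a tame almost complex structure for which $V$ is complex and the projection to $(M,J_M)$ is holomorphic. Near the middle fixed surface, use the structure induced from $L_1\oplus L_2$, in which the model is a complex hypersurface. Elsewhere, lift $J_M$ to the symplectic complement of the fibres; this is tame because the reduced forms tame $J_M$. Once the complex structure on the fibres is fixed the admissible choices are convex, so the two can be patched. Since $\pi_2(M)=0$, every genus zero relative stable map now lies over a single point of $M$.

For such maps $c_1\cdot\beta=V\cdot\beta>0$. So the class \eqref{rel} has real dimension $2r$, with $r\geq1$, and it is supported on a small diagonal $M\subset M^r$. There are three cases.
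\begin{itemize}
\item If $r\ge3$, it vanishes.
\item If $r=2$, it is a multiple of the diagonal, and the multiple can be computed over a point of $M\setminus Z$. The only maps there are the $m$-fold covers of the fibre that are totally ramified at the bottom and the top. They are unobstructed and give $\frac1m$ times the diagonal.
\item If $r=1$, the map is an $m$-fold cover of one component of a broken fibre, and the class is $\kappa_m[Z_\pm]$ for some number $\kappa_m$. Near one point of $Z$ we may take all the data to be standard. The piece is then the product of a disc and a complex surface, in which the component is a $(-1)$-curve meeting the divisor transversally once. Hence $\kappa_m=(-1)^{m-1}/m^2$, by the multiple cover formula \cite[Proposition 6.1]{GPS} for tangency order one.
\end{itemize}

\emph{Summation.} It follows that the only trees contributing to Theorem \ref{sum} are chains. A chain starts on one fixed surface, runs upward through some number of pieces, and ends on a fixed surface. All its edges have the same contact order $m$. With $l$ edges its weight is
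\[
m^l\cdot m^{-(l-1)}\cdot\kappa_m^2=m^{-3}.
\]
If it crosses the level $0$ exactly $k$ times, this weight is multiplied by the intersection number of the final surface with the image of the initial one under $\phi^k$. The possibilities are:
\[
\begin{array}{c|c|c|c}
\text{ends}&\text{range}&\text{monomial}&\text{intersection number}\\ \hline
Z_-\text{ to }Z_+&k\ge0&(pq^k)^m&-\phi^k(Z)\cdot Z\\
Z_+\text{ to }Z_-&k\ge1&(p^{-1}q^k)^m&-\phi^k(Z)\cdot Z\\
Z_-\text{ to }Z_-&k\ge1&q^{km}&\phi^k(Z)\cdot Z\\
Z_+\text{ to }Z_+&k\ge1&q^{km}&\phi^k(Z)\cdot Z
\end{array}
\]
Since $P$ and $Q$ vanish on rim tori, this proves the formula at $t=1$.

Any tree of relative stable maps with matching contact points projects to a relative $1$-cycle of $(Y,Z_-\cup Z_+)$. So only classes in the image of $\iota$ can have nonzero invariants. Such a class has area $\frac13P\cdot\beta+Q\cdot\beta$. Hence the coefficient in $F$ of each monomial in $p$ and $q$ is a Laurent polynomial in $t$.

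\emph{The variable $t$.} Let $X_n\to X$ be the $n$-fold cyclic cover defined by $u$. Every sphere has $n$ lifts, so the series of $X_n$, formed with the pullbacks of $P,Q,U$, is $nF$. The pullback of $U$ takes values in $n\bZ$ on the rim tori of $X_n$. Thus Theorem \ref{sum} for $X_n$ computes $nF$ modulo $t^n-1$.

The argument above applies to $X_n$, with $Z$ replaced by its $n$ disjoint lifts. A chain from the $i$th lift to the $(i+j)$th acquires the factor $t^{mj}$, and $\phi^k(Z)\cdot Z$ is replaced by the sum of the $c_{k,j'}$ over $j'\equiv j \pmod n$. Summing over $i$ gives a factor $n$. So the stated formula holds modulo $t^n-1$ for every $n$, and therefore holds exactly.
\end{proof}

\subsection{Products of surfaces}\label{products}
Both of our examples have $M=\Sigma\times T^2$ with a product form, where $\Sigma$ has positive genus, and $\phi=\psi\times\psi'$. Take simple closed curves $a,b\subset\Sigma$ meeting once, with $a\cdot b=1$, and similar curves $a',b'\subset T^2$. The Lagrangian tori $a\times a'$ and $b\times b'$ meet transversally in one point. Lagrangian surgery \cite{Pol} at that point gives a Lagrangian surface $Z$ of genus two. We have
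\begin{equation}\label{pairing}
(x\otimes x')\cdot(y\otimes y')=-(x\cdot y)(x'\cdot y').
\end{equation}
Since $Z\cdot Z=2$, we can orient $Z$ so that
\[
[Z]=a\otimes a'-b\otimes b' .
\]

\section{Differential Transcendence}

\subsection{The symplectomorphism}
Let $\Sigma$ have genus at least two, with $a,b$ in its first handle. Let $u\in H^1(\Sigma,\bZ)$ be intersection with a nonseparating curve in the second handle. Choose a simple closed curve $b^\sharp$ in these two handles which meets $a$ once and has $u(b^\sharp)=1$. Let $e$ be the boundary of a regular neighborhood of $a\cup b^\sharp$, and let $d$ be a simple closed curve in the first handle of class $a+b$.

Write $T_e,T_d$ for area-preserving Dehn twists, with the convention $T_d(x)=x+(x\cdot d)d$. Put $\psi=T_eT_d$, and let $\psi'$ be the rotation $a'\mapsto b'$, $b'\mapsto-a'$.

Both $e$ and $d$ lift to closed curves in the $\bZ$-cover of $\Sigma$ defined by $u$. We lift each twist to the product of the twists about all lifts of its curve. This defines $\tilde\phi$, and hence an extension of $u$ to $Y$. Denote again by $a,b$ two lifts through a common point. The preimage of the regular neighborhood of $a\cup b^\sharp$ is a chain of pairs of pants, so the lifts of $e$ have classes $\pm t^j(1-t)a$. Therefore the lift of $T_e$ fixes $a$ and sends $b$ to $b-(1-t^{-1})(1-t)a$. The lift of $T_d$ sends $a$ to $2a+b$ and $b$ to $-a$. So the lift of $\psi$ acts on the $\bZ[t^{\pm1}]$-span of $a,b$ by a matrix $A$ with
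\[
A=\begin{pmatrix}t+t^{-1}&-1\\1&0\end{pmatrix},\qquad
A^k=\begin{pmatrix}[k+1]&-[k]\\ [k]&-[k-1]\end{pmatrix},\qquad
[k]=\frac{t^k-t^{-k}}{t-t^{-1}} .
\]
At $t=1$ the matrix $A$ is unipotent. Thus $\phi_*$ has eigenvalues $\pm i$ on $\langle a,b\rangle\otimes\langle a',b'\rangle$, and assumption (3) holds.

By \eqref{pairing}, $c_k=(-1)^{k/2}\operatorname{tr}A^k$ for even $k$, and $c_k=(-1)^{(k-1)/2}\big((A^k)_{12}-(A^k)_{21}\big)$ for odd $k$. That is, for all $k\in\bZ$,
\begin{equation}\label{ck}
c_k(t)=\begin{cases}(-1)^{k/2}(t^k+t^{-k})&k\text{ even},\\[2pt]
2(-1)^{(k+1)/2}\,[k]&k\text{ odd}.\end{cases}
\end{equation}

\subsection{An analogue of H\"older's theorem}
Put $\theta=p\,\partial/\partial p$ and $h(x)=x/(1-x)^2$. We have $h(x)=h(x^{-1})$ and $c_{-k,-j}=c_{k,j}$, so Theorem \ref{formula} gives
\begin{equation}\label{g}
g:=-\theta^4F=\sum_{k\in\bZ}\sum_jc_{k,j}\,h(pq^kt^j).
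\end{equation}
Fix complex numbers $q,t$ with $0<|q|<1$ and $|t|=1$, where $t$ is not a root of unity. Then \eqref{g} converges to a meromorphic function of $p\in\bC^*$. By \eqref{ck}, for odd $k>0$ it has exactly $k$ poles on the circle $|p|=|q|^{-k}$.

\begin{prop}\label{holder}
The functions $g,\theta g,\theta^2g,\dots$ are algebraically independent over $\bC$.
\end{prop}

\begin{proof}
Put $q_1=(qt)^4$ and $q_2=(q/t)^4$, and write $(\rho f)(p)=f(q_1p)$. Let $K$ be the field of meromorphic functions on $\bC^*$ invariant under $p\mapsto q_2p$. It is stable under $\theta$ and $\rho$. An element of $K$ fixed by $\rho$ is invariant under the irrational rotation $t^8$, so it is constant.

By \eqref{ck} we can write $c_k=\lambda_kt^k+\lambda'_kt^{-k}$, where $\lambda_k,\lambda'_k$ are rational functions of $t$ that depend only on $k$ modulo $4$. The function $g-\rho g$ has the form \eqref{g}, with $c_k$ replaced by
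\[
d_k=c_k-t^4c_{k-4}=(1-t^8)\lambda'_kt^{-k}.
\]
Since $d_k=t^{-4}d_{k-4}$, it belongs to $K$. Hence $g_i=\theta^ig$ satisfies $\rho g_i=g_i+f_i$ with $f_i\in K$.

The next step is the standard reduction to a linear relation; compare \cite{HS}. Suppose that the ideal of relations among $g_0,\dots,g_n$ in $K[y_0,\dots,y_n]$ is nonzero. It is stable under the automorphism $\tilde\rho$ that acts by $\rho$ on $K$ and sends $y_i$ to $y_i+f_i$. Choose a monic relation $R$ whose leading monomial is minimal in the graded lexicographic order. The leading terms cancel in the relation $\tilde\rho R-R$, so $\tilde\rho R=R$. Now $\tilde\rho$ commutes with each $\partial/\partial y_i$. A suitable iterated derivative of $R$ is therefore a $\tilde\rho$-invariant polynomial $\sum\kappa_iy_i+f$ of degree exactly one. The $\kappa_i$ are fixed by $\rho$, so they are constants, not all zero. We obtain
\[
\sum_i\kappa_i\theta^ig=f'-f,
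\]
with $f$ invariant under $p\mapsto q_2p$ and $f'$ invariant under $p\mapsto q_1p$.

The poles of $f$ form finitely many orbits of $q_2^{\bZ}$, and those of $f'$ form finitely many orbits of $q_1^{\bZ}$. Each orbit meets a circle centered at the origin at most once. So the right side has a bounded number of poles on such circles. The left side has the same set of poles as $g$, for which this number is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
Take $X=X(M,\phi,Z)$ and $P$ as above, and put $\Phi=\cor{P,P,P}$. The field generated by the $\bq^\beta$ is stable under $\partial_P$ and has finite transcendence degree. If the $\partial_P^k\Phi$ were dependent over it, differentiating a minimal relation would show that they generate a field of finite transcendence degree over $\bC$. Then the $\partial_P^k\Phi$ with $k\ge1$ would satisfy a nonzero polynomial with constant coefficients. By the divisor axiom, the substitution $\bq^\beta\mapsto p^{P\cdot\beta}q^{Q\cdot\beta}t^{U\cdot\beta}$ sends $\partial_P^k\Phi$ to the expansion of $-\theta^{k-1}g$. This expansion converges for $|q|<|p|<1$ and $|t|=1$, so we contradict Proposition \ref{holder}.
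\end{proof}

\subsection{Cancelling the first Chern class}

\begin{lem}\label{bundle}
Let $X$ be a closed symplectic six-manifold, and let $\hat X\to X$ be a flat torus bundle with linear symplectic monodromy and $c_1(\hat X)=0$. Let $\zeta$ be the Poincar\'e dual of the zero section. Then
\[
\cor{\gamma_1,\gamma_2,\gamma_3\cup\zeta}^{\hat X}=\cor{\gamma_1,\gamma_2,\gamma_3}^{X}
\]
for all $\gamma_i\in H^*(X)$, where curve classes are identified by the zero section.
\end{lem}

\begin{proof}
Give $\hat X$ the sum of the base and fibre forms. Using the flat connection, combine a generic almost complex structure on $X$ with a family of compatible linear complex structures on the fibres. Over a sphere in $X$ the flat bundle is trivial. A holomorphic lift is then a map from $S^2$ to the torus whose energy equals its symplectic area. This area is zero, so the map is constant. For the same reason the kernel of the vertical linearized operator consists of the constants. Its index is the dimension of the torus, so it is surjective. Thus the moduli spaces for $\hat X$ are regular and are torus bundles over those for $X$. The constraint $\zeta$ selects one point in each fibre.
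\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
Let $\mathcal O$ be an order in an indefinite quaternion division algebra over $\bQ$. Let $\Gamma\subset SL_2(\bR)$ be a torsion-free subgroup of finite index in its group of norm one units. Then $\Gamma$ is the fundamental group of a closed hyperbolic surface $\Sigma_0$, whose genus $g_0$ we may take to be at least three. It acts linearly and symplectically on the torus
\[
(\mathcal O\otimes\bR)/\mathcal O=(\bR^2\oplus\bR^2)/\mathcal O .
\]
The flat $\bR^2$-bundle on $\Sigma_0$ has Euler number $\pm(g_0-1)$. Take two copies of the torus and choose the sign of the form suitably. This gives a flat symplectic $T^8$-bundle on $\Sigma_0$ with vertical Chern number $4g_0-4$.

In the construction above take $\Sigma=\Sigma_1\#\Sigma_0$, where $\Sigma_1$ has genus $g_0-1$ and contains the two handles supporting $\psi$. Then $\chi(\Sigma)=4-4g_0$. Collapsing $\Sigma_1$ defines a map $w:Y\to\Sigma_0$. We claim that
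\[
c_1(T^v)=\chi(\Sigma)\,w^*[\mathrm{pt}].
\]
The summand of $T^v$ tangent to $T^2$ is pulled back from the circle, so it is trivial. On the punctured surface $\Sigma_1$ choose a nowhere vanishing vector field with winding number zero along $d$. Its homotopy class relative to the boundary is preserved by $T_d$. It is also preserved by $T_e$, because $e$ bounds a subsurface of the interior. So the field extends without zeros over the mapping torus of the punctured $\Sigma_1$, and is independent of $s$ along the boundary. Over the remaining product region, extend it independently of $s$. Its zeros have total index $\chi(\Sigma)$, which proves the claim.

Pull the $T^8$-bundle back to $X$ by $w\circ\pi$. The total space has dimension $14$, and $c_1=0$ by Proposition \ref{construct}. Lemma \ref{bundle} and part (1) complete the proof.
\end{proof}

\section{Example: A Calabi--Yau Six-Manifold}

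We now prove Theorem \ref{B}. In Section \ref{products} take
\[
\Sigma=T^2,\qquad\psi=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\psi'=\mathrm{id},\qquad u=0 .
\]
The eigenvalues of $\psi$ are $\lambda^{\pm1}$, where $\lambda=(3+\sqrt5)/2$. So assumption (3) holds, and \eqref{pairing} gives
\[
c_k=\lambda^k+\lambda^{-k}.
\]
The bundle $T^v$ is pulled back from the circle, so $c_1(X)=0$. Since $H_1(Z)\to H_1(M)$ is onto, we have $H_1(Y,Z_-\cup Z_+)\cong\bZ^2$, and a class in the image of $\iota$ is determined by its degrees against $P$ and $Q$. Hence there are linear coordinates $\tau=(x,y,\tau_3,\dots,\tau_b)$ in which Theorem \ref{formula} reads
\[
\sF=\frac16\int_X\tau^3-G_\lambda-G_{1/\lambda}+f(y).
\]
Here $f(y)=2\sum_{k\geq1}c_k\Li(e^{ky})$ and
\[
G_\lambda(x,y)=\sum_{k\ge0}\lambda^k\Li(e^{x+ky})+\sum_{k\ge1}\lambda^{-k}\Li(e^{-x+ky}).
\]
The power series converge for $\operatorname{Re}y<-\log\lambda$ and $\operatorname{Re}y<\operatorname{Re}x<0$. They continue analytically along every path in $\operatorname{Re}y<-\log\lambda$ which avoids the hyperplanes $x+ky\in2\pi i\bZ$, $k\in\bZ$.

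The period vector \eqref{period} parametrizes a $b$-dimensional submanifold of $\bP^{2b+1}$. Let $j^r\Pi(\tau)$ be its $r$-jet at $\tau$, which is a point of the algebraic variety of $r$-jets of such submanifolds. Let $W_r$ be the Zariski closure of the $GL_{2b+2}$-translates of all these jets. It is unchanged by analytic continuation of $\sF$. We first find a deformation of $\sF$ that stays in every $W_r$.

\begin{lem}\label{deform}
There is a family of functions
\[
\sF_w=-w^{-1}G_\lambda-wG_{1/\lambda}+f(y)+R_w(\tau),\qquad w\in\bC^*,
\]
with $R_w$ polynomial in $\tau$ and $w^{\pm1}$, such that $\sF_1=\sF$ and the jets of the associated period vectors $\Pi_w$ lie in $W_r$ for all $w$ and $r$.
\end{lem}

\begin{proof}
Work near the set where $\operatorname{Im}x=\pi$ and $y<-\log\lambda$ is real. There all arguments of $\Li$ are negative, and we use the principal branch. By the inversion formula, $\Li(e^{-x})-\Li(e^x)$ is a cubic polynomial $B(x)$. Shifting the indices of summation gives
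\[
G_\lambda(x+y,y)=\lambda^{-1}\big(G_\lambda(x,y)+B(x)\big),
\]
and likewise with $\lambda^{-1}$ in place of $\lambda$. Iterating, we find for all $n\ge0$ that
\[
\sF(x+ny,y,\tau_3,\dots)=-\lambda^{-n}G_\lambda-\lambda^nG_{1/\lambda}+f(y)+R(\tau;\lambda^n,n),
\]
where $R(\tau;w,\nu)$ is a fixed polynomial in $\tau$, $w^{\pm1}$ and $\nu$. A linear change of the coordinates $\tau$ acts linearly on $\Pi$. So the jets of the period vector of the right side lie in $W_r$. When $(\lambda^n,n)$ is replaced by $(w,\nu)$, these jets depend algebraically on $(w,\nu)$. The points $(\lambda^n,n)$ are Zariski dense in $\bC^*\times\bC$, so the jets lie in $W_r$ for all $(w,\nu)$. Put $\nu=0$.
\end{proof}

Denote the derivative at $w=1$ by a dot. Then $\dot\sF=G_\lambda-G_{1/\lambda}+\dot R$.

\begin{lem}\label{quadratic}
If $X$ has an algebraic mirror, then $\dot\sF=E(\Pi,\Pi)$ for a constant symmetric bilinear form $E$ on $\bC^{2b+2}$.
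\end{lem}

\begin{proof}
Let $S$ be as in Definition \ref{mirror}. A frame at a point of $S$ extends to a local flat frame, in which the given section defines a germ of a map to $\bP^{2b+1}$. After shrinking $S$, these germs are immersions. Their jets are computed by iterating the algebraic connection. We thus get a dominant $GL_{2b+2}$-equivariant morphism from the frame bundle to $W_r$. By generic smoothness, it is a submersion to the smooth locus of $W_r$ over a dense Zariski open subset of $S$.

Choose a point $\tau^0$ which lies in these subsets for all $r$. The tangent space of $W_r$ at $j^r\Pi(\tau^0)$ is then spanned by the orbit directions and the derivatives in $\tau$. By Lemma \ref{deform} it contains the derivative of $j^r\Pi_w(\tau^0)$ at $w=1$. Hence there is a constant matrix $\xi_r$ such that, to order $r-1$ at $\tau^0$, the vector $\dot\Pi-\xi_r\Pi$ is a combination of $\Pi$ and the $\partial_i\Pi$ with holomorphic coefficients.

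Let $\{\,,\}$ be the symplectic form that pairs the first component of \eqref{period} with the last, and $\tau_i$ with $\partial_i\sF$. Direct computation gives
\[
\{\Pi,\partial_i\Pi\}=0,\qquad\{\Pi,\dot\Pi\}=2\dot\sF .
\]
So $2\dot\sF=\{\Pi,\xi_r\Pi\}$ to order $r-1$. Thus $\dot\sF$ agrees to arbitrarily high order with elements of the finite-dimensional space of quadratic forms in $\Pi$. It therefore belongs to that space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\dot\sF=E(\Pi,\Pi)$. Fix $k\geq0$, and put $\ell=x+ky$ and $s_k=\lambda^k-\lambda^{-k}$. Continue the identity analytically to a neighborhood of a general point of $\{\ell=0\}$. A small loop around this hyperplane adds $-\pi i\ell^2$ to $\Li(e^\ell)$ and fixes all the other terms. Going around $m$ times therefore has the effect
\[
\dot\sF\mapsto\dot\sF-\pi i\,m\,s_k\ell^2,\qquad
\Pi\mapsto\Pi+2\pi i\,m\,c_k\ell\,(v+kv'),
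\]
where $v,v'$ are the basis vectors of the components $\partial_x\sF$ and $\partial_y\sF$. Comparing the terms linear in $m$ gives
\[
E(v+kv',\Pi)=-\frac{s_k}{4c_k}\,(x+ky).
\]
Continuing back, this holds on the original branch for every $k\ge0$. The left side is an affine function of $k$. Taking second differences in $k$ and comparing coefficients of $x$, we find that $s_k/c_k=\tanh(k\log\lambda)$ is affine in $k$. This is false. By Lemma \ref{quadratic}, $X$ has no algebraic mirror.
\end{proof}

\appendix
\section{Computations}

By Theorem \ref{formula}, the instanton number of the monomial $p^{\pm1}q^kt^j$ is $-c_{k,j}$ for $k\geq1$, and that of $q^kt^j$ is $2c_{k,j}$. The instanton number of $p$ is $-2$ in both examples. The first values of $c_k$ are as follows.
\[
\begin{array}{c|l|r}
k&\text{Section 3}&\text{Section 4}\\ \hline
1&-2&3\\
2&-(t^2+t^{-2})&7\\
3&2(t^2+1+t^{-2})&18\\
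4&t^4+t^{-4}&47\\
5&-2(t^4+t^2+1+t^{-2}+t^{-4})&123\\
6&-(t^6+t^{-6})&322
\end{array}
\]

\end{document}
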